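\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}

\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cR}{\mathcal R}
\newcommand{\cC}{\mathcal C}
\newcommand{\cP}{\mathcal P}
\newcommand{\cU}{\mathcal U}
\newcommand{\cW}{\mathcal W}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\vol}{vol}

\begin{document}
\title[The circle problem for almost all lattices]{On the remainder in the circle problem for almost all lattices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For almost every unimodular lattice in the plane, we show that the number of lattice points in the disc of radius $T$ about the origin differs from the area by $O(T^{19/36+\epsilon})$. The conjectured exponent is $1/2$. With the exponent $8/15$, the bound holds for all centers simultaneously.
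\end{abstract}

\maketitle

\section{Introduction}
Let $\Lambda\subset\R^2$ be a lattice of covolume one. Write $B_T(z)$ for the disc of radius $T$ about $z$, and $B_T=B_T(0)$. For a disc $B$ we study the remainder
$$\cR_B(\Lambda)=\#(\Lambda\cap B)-\vol(B).$$
Estimating $\cR_{B_T}(\Z^2)$ is Gauss's circle problem, and a general $\Lambda$ corresponds to counting integer points in an ellipse.

The bound $\cR_{B_T}(\Lambda)=O_\Lambda(T^{2/3})$ goes back to Sierpi\'nski and Landau. Huxley \cite{Hux03} lowered the exponent to $\frac{131}{208}=0.6298\ldots$, up to $\epsilon$. For $\Z^2$ this was improved to $0.6289\ldots$ by Li and Yang \cite{LY23}, and recently to $\frac{209}{335}=0.6238\ldots$ by Cen, Gao, Zhang and Zhang \cite{CGZZ26}. No lattice admits an exponent below $\frac12$ (see the survey \cite{IKKN06}), and Hardy's conjecture asserts that $\frac12+\epsilon$ is admissible.

One hopes to do better for a typical lattice. G\"otze \cite{Got98} conjectured that for a generic lattice in $\R^d$ the remainder for balls is $O(T^{(d-1)/2+\epsilon})$, which for $d=2$ is Hardy's exponent. Schmidt's metric theorem \cite{Sch60} gives $O(T^{d/2+\epsilon})$, and in the plane this is trivial. The conjectured size is known in the mean square over various families of lattices \cite{PT02,HIW04,Hol13,Kel15}. From such an estimate Kelmer \cite{Kel15} deduced the conjectured bound for almost every lattice along any fixed exponentially growing sequence of radii. These results do not control all radii at once, and we know of no bound in the literature for almost every planar lattice that improves on the bounds for individual lattices.

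Here we treat all radii, and close more than three quarters of the gap between the exponents above and the conjectured one. Let $X_2=\SL_2(\Z)\backslash\SL_2(\R)$ be the space of unimodular lattices, with its invariant probability measure $\mu$.

\begin{thm}\label{t:main}
For $\mu$-almost every $\Lambda\in X_2$, every $\epsilon>0$ and all $T\geq1$,
$$\cR_{B_T}(\Lambda)=O_{\Lambda,\epsilon}(T^{19/36+\epsilon}).$$
Moreover, for every compact $\cC\subset X_2$,
\begin{equation}\label{e:max12}
\Big(\int_{\cC}\sup_{1\leq t\leq T}|\cR_{B_t}(\Lambda)|^{12}\,d\mu(\Lambda)\Big)^{1/12}=O_{\cC,\epsilon}(T^{19/36+\epsilon}).
\end{equation}
\end{thm}

\begin{rem}
We have $\frac{19}{36}=\frac12+\frac1{36}=0.5277\ldots$. Thus we fall short of G\"otze's conjecture, and we only treat $d=2$. Remark \ref{r:loss} identifies the frequencies responsible for the loss.
\end{rem}

With a slightly larger exponent, $\frac8{15}=0.5333\ldots$, we can handle every disc in the plane.

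\begin{thm}\label{t:centers}
For $\mu$-almost every $\Lambda\in X_2$, every $\epsilon>0$ and all $T\geq 1$,
$$\sup_{z\in\R^2}|\cR_{B_T(z)}(\Lambda)|=O_{\Lambda,\epsilon}(T^{8/15+\epsilon}).$$
Moreover, for every compact $\cC\subset X_2$,
\begin{equation}\label{e:max20}
\Big(\int_{\cC}\sup_{1\leq t\leq T}\sup_{z\in\R^2}|\cR_{B_t(z)}(\Lambda)|^{20}\,d\mu(\Lambda)\Big)^{1/20}=O_{\cC,\epsilon}(T^{8/15+\epsilon}).
\end{equation}
\end{thm}

The proofs go through high moments. Poisson summation expresses the remainder through sums over dual lattice vectors of length about $K$. The radius and the shape of the lattice supply three parameters, in which these sums oscillate at frequency $TK$. Three parameters allow decoupling only up to the sixth moment. We therefore let the center move as well, even in Theorem \ref{t:main}. One coordinate of the center raises the critical exponent to $12$, and both raise it to $20$. Since the center only matters modulo the lattice, returning from an average over one of its coordinates to a single value costs a factor $K$ rather than $TK$. For very small $K$ we use periodicity in the same way with polynomial phases, and reach the exponent $90$. For large $K$ we stop decoupling at sectors of angle $T^{-2/3}$, on which there is a good pointwise bound.

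The decoupling inequality itself is essentially known. In their work on the elliptic maximal function, Lee, Lee and Oh \cite{LLO23} observed that the family of all ellipses leads to a cone over a nondegenerate curve in $\R^4$, and used variable coefficient decoupling with the exponents $12$ and $20$. The underlying iteration is that of \cite{PS07,BHS20}. We derive the $\ell^2$ form that we need from the theorem of Bourgain, Demeter and Guth \cite{BDG16}. Decoupling was first brought to this circle of problems, through the first spacing problem, by Bourgain and Watt \cite{BW18}. Our pointwise bound is the classical $T^{2/3}$ argument organized by Farey fractions, as in \cite{IM88}. Taking a supremum over the lower coefficients of a polynomial phase is familiar from Vinogradov's method.

We record two consequences. The first concerns Weyl's law.

\begin{cor}\label{c:weyl}
For $\mu$-almost every $\Lambda$, the number of Laplace eigenvalues of the flat torus $\R^2/\Lambda$ not exceeding $E$ is $\frac{E}{4\pi}+O_{\Lambda,\epsilon}(E^{19/72+\epsilon})$.
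\end{cor}

The second bounds the size of the exceptional set in the three-dimensional manifold $X_2$.

\begin{cor}\label{c:dim}
For $\frac{19}{36}<\vartheta<\frac23$, the set of $\Lambda\in X_2$ for which $\cR_{B_T}(\Lambda)$ is not $O(T^\vartheta)$ has Hausdorff dimension at most $3-\frac{12\vartheta-19/3}{2-\vartheta}$.
\end{cor}

\section{Preliminary estimates}
In this section we reduce the problem to exponential sums and collect the elementary facts about them that are needed later.

\subsection{Notations}
We write $e(x)=e^{2\pi ix}$, and use $\ll$ and $\asymp$ in the usual way. We fix a small $\eta\in(0,\frac1{10})$, on which implied constants may depend, and write $X\lesssim Y$ if $X\ll T^{C\eta}Y$ for an absolute constant $C$. The parameter $T$ is always assumed to be large. Dyadic intervals are half open.

Let $\cP\subset\R^3$ be the open cone of positive definite forms $P(a,b)=P_1a^2+P_2ab+P_3b^2$. Put
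$$\det P=P_1P_3-P_2^2/4,\qquad f_P(s)=\sqrt{P(s,1)}.$$
Let $\cP_1$ be the set of forms of determinant one. The map $g\mapsto Q_g$, where $Q_g(w)=\|w\,{}^tg^{-1}\|^2$, sends Haar measure on $\SL_2(\R)$ to a smooth measure $dQ$ on $\cP_1$, invariant under $\GL_2(\Z)$. In the coordinates $P=\tau^2Q$, Lebesgue measure on $\cP$ is locally comparable to $d\tau\,dQ$.

\subsection{Smoothed sums}
Fix a smooth even function $\psi\geq0$ on $\R^2$, supported in the unit disc and of integral one. Let
$$\Sigma_T(t,Q,\alpha)=\sum_{0\neq w\in\Z^2}\frac{\hat\psi(T^{-1/2}w)}{Q(w)^{3/4}}\,e\big(t\sqrt{Q(w)}+\alpha\cdot w\big).$$

\begin{lem}\label{l:smooth}
Uniformly for $g$ in a compact subset of $\SL_2(\R)$, $\alpha\in\R^2$ and $T\leq r\leq2T$,
$$\cR_{B_r(\alpha g)}(\Z^2g)\ll T^{1/2}\Big(1+\sup_{T/2\leq t\leq3T}|\Sigma_T(t,Q_g,\alpha)|\Big).$$
\end{lem}
\begin{proof}
Put $h=T^{-1/2}$, $\psi_h(x)=h^{-2}\psi(x/h)$ and $Q=Q_g$. Let $\chi_t$ be the indicator function of $\{x:\|xg\|\leq t\}$, and let $N(t)=\sum_{n\in\Z^2}(\chi_t*\psi_h)(n-\alpha)$. For a suitable constant $C$, the number of lattice points in $B_r(\alpha g)$ lies between $N(r-Ch)$ and $N(r+Ch)$. Also $\pi(r\pm Ch)^2=\pi r^2+O(T^{1/2})$. By Poisson summation,
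$$N(t)-\pi t^2=t\sum_{w\neq0}\frac{J_1(2\pi t\sqrt{Q(w)})}{\sqrt{Q(w)}}\,\hat\psi(hw)\,e(\alpha\cdot w).$$
Insert $J_1(x)=\sqrt{2/(\pi x)}\cos(x-\frac{3\pi}4)+O(x^{-3/2})$ and use the symmetry $w\mapsto-w$. The right side becomes $\pi^{-1}t^{1/2}\operatorname{Re}\big(e(-\frac38)\Sigma_T(t,Q,\alpha)\big)+O(1)$.
\end{proof}

We will cut $\Sigma_T$ into pieces of the following form. Let $I$ be a subinterval of a fixed bounded interval, let $1\leq K\leq T$ and $K<K'\leq(1+T^{-2\eta})K$, and put
\begin{equation}\label{e:S}
\begin{gathered}
\cW=\{(a,b)\in\Z^2:\ K\leq b<K',\ a/b\in I\},\\
S(t,Q,\alpha)=\sum_{w\in\cW}A(Q,w)\,e\big(t\sqrt{Q(w)}+\alpha\cdot w\big).
\end{gathered}
\end{equation}
The amplitude $A$ is smooth. We assume that for $|w|\asymp K$ and $Q$ in a compact set, $A$ and each of its $Q$-derivatives are $O(1)$, and $\nabla_wA=O(K^{-1})$. This is satisfied by $A=K^{3/2}Q(w)^{-3/4}\hat\psi(hw)$, uniformly in $h>0$. We extend $A$ to $\cP$ by $A(\tau^2Q,w)=A(Q,w)$.

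Suprema of such sums are controlled by integrals as follows.

\begin{lem}\label{l:sup}
Let $G(t,\gamma)$, for $t\in\R$ and $\gamma\in(\R/\Z)^k$, be a sum of $O(T^2)$ exponentials with bounded coefficients. Suppose that its frequencies are $O(K)$ in $t$ and $O(N_j)$ in $\gamma_j$, where $K,N_j\geq1$. Then for fixed $c>0$ and $p\geq1$,
$$\sup_{T\leq t\leq(1+c)T}\sup_\gamma|G|^p\ll1+KN_1\cdots N_k\int_{(1-c)T}^{(1+2c)T}\int_{(\R/\Z)^k}|G|^p\,d\gamma\,dt.$$
\end{lem}
\begin{proof}
We have $G=G*\kappa$, where $\kappa$ is the product of a dilated Schwartz function in $t$ and de la Vall\'ee Poussin kernels in the $\gamma_j$. Here $\|\kappa\|_1\ll1$, $\|\kappa\|_\infty\ll KN_1\cdots N_k$, and the integral of $|\kappa|$ over $|t|\geq cT$ is $O_L(T^{-L})$ for every $L$. Now use $|G|^p\ll|G|^p*|\kappa|$, which follows from H\"older's inequality.
\end{proof}

\subsection{Sums over thin sectors}
For $w=(a,b)\in\cW$ let $q(w)=b/\gcd(a,b)$ be the denominator of its slope $a/b$. Let $H_0$ be the power of two with $T^{1/3}\leq H_0<2T^{1/3}$, and put
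$$\cW^\sharp=\{w\in\cW:q(w)>H_0\}.$$
This set is empty unless $K\gg T^{1/3}$. A subscript $J$ on a set of vectors will select those with slope in $J$.

\begin{lem}\label{l:sector}
Let $J$ be a dyadic interval of length $H_0^{-2}$. Then $\#\cW_J^\sharp\ll K^2T^{-2/3}$. Uniformly for $P$ in a compact subset of $\cP$ and $\alpha\in\R^2$,
$$\sum_{w\in\cW_J^\sharp}A(P,w)\,e\big(T\sqrt{P(w)}+\alpha\cdot w\big)\ll K^{3/2}T^{-1/2}\log T.$$
\end{lem}
\begin{proof}
Fractions with denominators in $(H,2H]$ are $(2H)^{-2}$-separated. For $H\geq H_0$ the interval $J$ therefore contains $O(H^2H_0^{-2})$ of them, and each is the slope of $O(K/H)$ points of $\cW$. Summing over powers of two with $H_0\leq H<2K$ proves the first claim.

The interval $J$ contains at most one fraction with denominator at most $H_0$. If there is one, call it $r/q$. Otherwise let $r/q$, with $q\leq H_0$, be a Dirichlet approximation to a point of $J$. In both cases we take $\gcd(r,q)=1$, and we have $|s-r/q|\leq2/(qH_0)$ on $J$. Put $l(w)=aq-br$. Then $\cW_J^\sharp$ consists exactly of the $w\in\cW_J$ with $l(w)\neq0$, and these satisfy $|l(w)|\ll K/H_0$.

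Fix $l\neq0$. By convexity, the points of $\cW_J$ with $l(w)=l$ are $w_l+k(r,q)$, where $k$ runs over $n_l$ consecutive integers. Along this segment the amplitude has bounded variation, and the second derivative of the phase with respect to $k$ is
$$\frac{T\,l^2\det P}{P(w)^{3/2}}\asymp\nu_l:=\frac{Tl^2}{K^3}\ll\frac{T^{1/3}}K.$$
By van der Corput's second derivative test \cite[Theorem 2.2]{GK91} and partial summation, the segment contributes $O(n_l\nu_l^{1/2}+\nu_l^{-1/2})$. Since $\sum_ln_l=\#\cW_J^\sharp$, the total is
$$\ll K^2T^{-2/3}\Big(\frac{T^{1/3}}K\Big)^{1/2}+K^{3/2}T^{-1/2}\sum_{1\leq l\ll K}\frac1l\ll K^{3/2}T^{-1/2}\log T.\qedhere$$
\end{proof}

\subsection{Nondegenerate phases}
Call a smooth real function $\phi(x,s)$, with $x\in\R^N$ and $s\in\R$, \emph{$n$-nondegenerate} at a point if the vectors $\nabla_x\partial_s^j\phi$, $0\leq j\leq n$, are linearly independent there. This implies $k$-nondegeneracy for $k<n$. When $N=n+1$, it says that the components of $\nabla_x\phi$, as functions of $s$, have nonzero Wronskian.

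For $Q\in\cP_1$ let $u(Q,s)=Q_1s+Q_2/2$. This is the cotangent of the angle between $(1,0)$ and $(s,1)$ in the metric $Q$. In the next lemma the variables are $x=(P,\beta)$, where $P\in\cP$.

\begin{lem}\label{l:wronskian}
There is a discrete set $Z\subset\R$ such that for all $Q_0\in\cP_1$ and $s_0\in\R$, the following hold at the point $P=Q_0$, $\beta=0$, $s=s_0$.
\begin{enumerate}
\item[(a)] At least one of $f_P(s)+\beta s$ and $f_P(s)+\beta$ is $3$-nondegenerate.
\item[(b)] The phase $f_P(s)+\beta_1s+\beta_2$ is $4$-nondegenerate.
\item[(c)] The phase $f_P(s)+\sum_{j=0}^6\beta_js^j$ is $9$-nondegenerate if $u(Q_0,s_0)\notin Z$.
\end{enumerate}
\end{lem}
\begin{proof}
Write $f=f_{Q_0}$. We have $\nabla_Pf_P=(s^2,s,1)/(2f)$ at $P=Q_0$. Multiplying all the functions by $f$ does not affect the vanishing of a Wronskian. In (b) we may therefore use $1,s,s^2,f,sf$, whose Wronskian is a nonzero constant times
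$$f'''(sf)''''-f''''(sf)'''=4(f''')^2-3f''f''''=9f^{-10}\neq0.$$
The last equality follows by differentiating $f''=f^{-3}$ twice. In particular $f'''$ and $(sf)'''$ have no common zero. Up to constants, these are the Wronskians of $1,s,s^2,f$ and of $1,s,s^2,sf$, which proves (a).

For (c), write $Q=Q_0$ and note that $Q_1f^2=1+u^2$, where $u=u(Q,s)$ is an affine function of $s$. So the components of $\nabla_x\phi$ span the same space as
$$u^j\quad(0\leq j\leq6),\qquad u^j(1+u^2)^{-1/2}\quad(0\leq j\leq2).$$
These ten functions of $u$ are real analytic and linearly independent on $\R$. Hence their Wronskian is not identically zero, and we take $Z$ to be its zero set.
\end{proof}

\section{Inductive bound}
Put $p_n=n(n+1)$ and $\Gamma(v)=(v,v^2,\ldots,v^n)$. We use the decoupling theorem of \cite{BDG16} in the following form; see \cite[Theorem 1.2 and \S3]{GLYZ21}. Let $\delta<1$ be a power of two. For each dyadic interval $J\subset[0,1)$ of length $\delta$, let $G_J\in L^{p_n}(\R^n)$ have Fourier support within distance $C\delta^n$ of $\Gamma(J)$. Then
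\begin{equation}\label{e:BDG}
\Big\|\sum_JG_J\Big\|_{p_n}\ll_{n,C,\epsilon}\delta^{-\epsilon}\Big(\sum_J\|G_J\|_{p_n}^2\Big)^{1/2}.
\end{equation}
By Fubini's theorem and Minkowski's inequality, \eqref{e:BDG} also holds for functions on $\R^N$ if the hypothesis is imposed on the projections of their Fourier supports to $n$ of the coordinates.

Throughout this section $\phi$ is $n$-nondegenerate at $(x_0,s_0)$, with $n\geq2$. We choose a ball $U$ about $x_0$ and an open interval $I_0$ about $s_0$ that are sufficiently small in terms of $\phi$. For large $R$, let $\Omega$ be a set of $O(R^2)$ pairs
$$\omega=(\lambda,s)\in[R,R+R^{1-\eta}]\times I_0.$$
Let $A_\omega\in C_c^\infty(U)$ have derivatives of each order bounded uniformly in $\omega$ and $R$, and put
\begin{equation}\label{e:F}
F_\omega(x)=A_\omega(x)e(\lambda\phi(x,s)),\qquad F=\sum_{\omega\in\Omega}F_\omega,\qquad F_J=\sum_{\omega:\,s\in J}F_\omega.
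\end{equation}
In this section $\lesssim$ is defined with $R$ in place of $T$. In the applications $T\leq R\leq2T^2$, so the two meanings agree.

\begin{prop}\label{p:dec}
Let $\theta\leq1$ be a power of two with $\theta\gg R^{-1/n}$. For every $L$,
$$\|F\|_{p_n}\ll_L R^{3\eta}\Big(\sum_{|J|=\theta}\|F_J\|_{p_n}^2\Big)^{1/2}+R^{-L},$$
where the sum is over dyadic intervals.
\end{prop}
\begin{proof}
Write $p=p_n$, and let $\delta$ be the power of two with $R^{-\eta/n}\leq\delta<2R^{-\eta/n}$. Let $I$ be a dyadic interval meeting $I_0$, whose length $\ell$ satisfies
\begin{equation}\label{e:range}
R^{-(1-2\eta)/n}\leq\ell\leq R^{-2\eta}.
\end{equation}
We first show that
\begin{equation}\label{e:step}
\|F_I\|_p\ll\delta^{-\eta}\Big(\sum_{J\subset I,\ |J|=\delta\ell}\|F_J\|_p^2\Big)^{1/2}+R^{-L}.
\end{equation}

Let $s_I$ be the left endpoint of $I$, and put $y_j=\partial_s^j\phi(x,s_I)/j!$ for $0\leq j\leq n$. Together with $N-n-1$ of the coordinates of $x$, these form a coordinate system $y$ on $U$. Because $U$ and $I_0$ are small, the derivatives of the coordinate change and of its inverse are bounded uniformly in $I$. In particular, $L^p$ norms in $x$ and in $y$ are comparable. For $s\in I$, Taylor's formula gives
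$$\phi(x,s)=\sum_{j=0}^ny_j(s-s_I)^j+E(y,s),$$
where every $y$-derivative of $E$ is $O(\ell^{n+1})$. Hence
$$F_\omega=G_\omega(y)\,e\Big(\lambda\sum_{j=0}^ny_j(s-s_I)^j\Big),$$
where $G_\omega$ is supported in a bounded set and its derivatives of order $k$ are $O(D^k)$, with $D=1+R\ell^{n+1}$. Smoothly truncating $\hat G_\omega$ to the ball of radius $R^\eta D$ changes $G_\omega$ in $L^p$ by less than any negative power of $R$. So in proving \eqref{e:step} we may assume that $\hat G_\omega$ is supported in this ball.

Put $v=(s-s_I)/\ell\in[0,1)$, and let $\xi_j$ be the variable dual to $y_j$. On the Fourier support of $F_\omega$ we then have, for $1\leq j\leq n$,
$$\frac{\xi_j}{R\ell^j}=\frac\lambda Rv^j+O\Big(R^\eta\Big(\frac1{R\ell^n}+\ell\Big)\Big)=v^j+O(R^{-\eta}),$$
by \eqref{e:range} and the restriction on $\lambda$. Since $R^{-\eta}\leq\delta^n$, we can rescale the variables $y_1,\ldots,y_n$ and apply \eqref{e:BDG} with $\epsilon=\eta$. This proves \eqref{e:step}.

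Now let $\ell_0$ be the largest power of two not exceeding $R^{-2\eta}$. If $\theta\geq\ell_0$, the proposition follows from the triangle and Cauchy--Schwarz inequalities. Otherwise, use these to pass to intervals of length $\ell_0$, at a cost $O(R^\eta)$. Then apply \eqref{e:step} repeatedly, for as long as \eqref{e:range} holds and $\delta\ell\geq\theta$. There are $O_\eta(1)$ steps, and their total cost is $O(\theta^{-\eta})=O(R^\eta)$. We end at a length $\ell$ with $1\leq\ell/\theta\ll R^{2\eta/n}$. A final use of the Cauchy--Schwarz inequality brings us to length $\theta$ at a cost $O(R^\eta)$.
\end{proof}

Proposition \ref{p:dec} reaches only intervals of length $R^{-1/n}$. To use information on shorter intervals, we induct on the degree.

\begin{prop}\label{p:inductive}
Let $M$ be a power of two with $1\leq M\ll R^{1/2}$, and let $B\gg1$ and $\rho\geq R^{-1}$. Suppose that
$$\|F_J\|_\infty\leq B,\qquad\|F_J\|_2^2\leq\rho B^2$$
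for every dyadic interval $J$ of length $1/M$. Then
$$\|F\|_{p_n}^{p_n}\lesssim\rho\,(B^2M)^{p_n/2}\prod_{k=3}^n\Big(1+\frac{M^k}R\Big).$$
\end{prop}
\begin{proof}
Put $\theta_2=1/M$. For $k\geq3$ let $\theta_k$ be the least power of two that is at least $\max(1/M,R^{-1/k})$, and let $m_k=M\theta_k$. Then $\theta_k$ is nondecreasing in $k$, and $m_k^k\asymp1+M^k/R$. We claim that for $2\leq k\leq n$ and every dyadic $I$ with $\theta_k\leq|I|\leq1$,
\begin{equation}\label{e:claim}
\|F_I\|_{p_k}^{p_k}\lesssim\rho B^{p_k}(M|I|)^{p_k/2}\prod_{j=3}^km_j^j.
\end{equation}
The proposition is the case $k=n$, $|I|=1$.

Apply Proposition \ref{p:dec}, in degree $k$, to the subsum $F_I$. This reduces \eqref{e:claim} to the case $|I|=\theta_k$. The error $R^{-L}$ is absorbed, because the right side of \eqref{e:claim} is $\gg R^{-1}$. For $k=2$ that case is $\|F_I\|_6^6\leq B^4\|F_I\|_2^2\leq\rho B^6$.

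For $k\geq3$ and $|I|=\theta_k$ we have $\|F_I\|_\infty\leq Bm_k$. Since $p_k-p_{k-1}=2k$, the claim in degree $k-1$ gives
$$\|F_I\|_{p_k}^{p_k}\leq(Bm_k)^{2k}\|F_I\|_{p_{k-1}}^{p_{k-1}}\lesssim\rho B^{p_k}m_k^{2k+p_{k-1}/2}\prod_{j=3}^{k-1}m_j^j.$$
As $2k+p_{k-1}/2=p_k/2+k$, this is \eqref{e:claim}.
\end{proof}

\section{Proof of main results}
We first prove three maximal estimates for the sums \eqref{e:S}. The size predicted by Hardy's conjecture corresponds to $K^{3/2}$.

\begin{prop}\label{p:max}
Let $Q_0\in\cP_1$ and $s_0\in\R$ satisfy $u(Q_0,s_0)\notin Z$. There are a neighborhood $\cU\subset\cP_1$ of $Q_0$, an open interval $I_0\ni s_0$ and a constant $c>0$ with the following property. For any sum \eqref{e:S} with $I\subset I_0$, put
$$S^*(Q)=\sup_{T\leq t\leq(1+c)T}|S(t,Q,0)|,\qquad S^{**}(Q)=\sup_{T\leq t\leq(1+c)T}\sup_{\alpha\in\R^2}|S(t,Q,\alpha)|,$$
and let $H_*=\min(K,T^{1/3})$. Then
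\begin{align}
\|S^*\|_{L^{12}(\cU)}&\lesssim K^{3/2}\big(TK^{-4}+T^{1/3}\big)^{1/12},\label{e:12}\\
\|S^{**}\|_{L^{20}(\cU)}&\lesssim K^{3/2}\big(TK^{-7}+1+H_*^5/T\big)^{1/20},\label{e:20}\\
\|S^{**}\|_{L^{90}(\cU)}&\lesssim K^{3/2}\big(TK^{22}\big)^{1/90}\qquad\text{if }K\leq T^{1/8}.\label{e:90}
\end{align}
\end{prop}
\begin{proof}
We use the three phases of Lemma \ref{l:wronskian}, choosing a nondegenerate one in case (a). For each of them take a ball $U$ about $(Q_0,0)$ as in Section 3, and let $I_0$ be an interval that is suitable for all three. In each case fix $\chi\in C_c^\infty(U)$, with $0\leq\chi\leq1$, that equals $1$ near $(Q_0,0)$. Choose $\cU$ and $c$ so small that $\chi(\tau^2Q,\beta)=1$ whenever $Q\in\cU$, $1-c\leq\tau\leq1+2c$ and all $|\beta_j|\leq c$.

We begin with \eqref{e:12} and \eqref{e:20}, for which $n=3$ and $n=4$ respectively. Put
$$R=TK,\qquad t=T\tau,\qquad P=\tau^2Q,\qquad\alpha=T(\beta_1,\beta_2).$$
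For $w=(a,b)$ and $s=a/b$, the phase in \eqref{e:S} becomes
$$t\sqrt{Q(w)}+\alpha\cdot w=Tb\,\big(f_P(s)+\beta_1s+\beta_2\big).$$
When $n=3$, we keep the variable $\beta_j$ selected by Lemma \ref{l:wronskian}(a) and set the other one to zero. Since $R\leq T^2$, the numbers $\lambda=Tb$ lie in $[R,R+R^{1-\eta}]$. So if $S'$ is the part of $S$ coming from a subset of $\cW$, then $F=\chi S'$ has the form \eqref{e:F}.

For fixed $Q$, apply Lemma \ref{l:sup} to $S'$ in $t$ and in the $n-2$ retained coordinates of $\alpha$, with $N_j=K$. As $\beta_j$ runs over $[-c,c]$, the variable $\alpha_j$ runs over many periods. Hence the integral over a period is bounded by a constant times the integral over $|\beta_j|\leq c$. Integrating over $Q$ and using $dt=T\,d\tau$, we obtain
\begin{equation}\label{e:transfer}
\int_{\cU}\sup|S'|^{p_n}\,dQ\ll1+TK^{n-1}\|F\|_{p_n}^{p_n}.
\end{equation}
The supremum is over $T\leq t\leq(1+c)T$ and the retained coordinates of $\alpha$. In particular, it includes $\alpha=0$.

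Split $\cW$ into $\cW^\sharp$ and the $O(\log T)$ sets
$$\cW^H=\{w\in\cW:H/2<q(w)\leq H\},\qquad H=1,2,4,\ldots,H_0.$$
It suffices to bound the right side of \eqref{e:transfer} for each of these sets.

Consider first a nonempty $\cW^H$, so that $H\ll H_*$. Take $M=H^2$. Then $M\ll R^{1/2}$, because $H_*^4\leq KT$. A dyadic interval of length $1/M$ contains at most one fraction with denominator at most $H$, and therefore the slopes of only $O(K/H)$ points of $\cW^H$. Proposition \ref{p:inductive}, with $B\asymp K/H$ and $\rho\asymp1$, gives
$$\|F\|_{p_n}^{p_n}\lesssim K^{p_n}\prod_{k=3}^n\Big(1+\frac{H_*^{2k}}R\Big).$$
Using $H_*\leq K$, we get
\begin{align*}
TK^2\|F\|_{12}^{12}&\lesssim K^{13}(R+H_*^6)\leq K^{18}(TK^{-4}+H_*),\\
TK^3\|F\|_{20}^{20}&\lesssim K^{22}\big(R+H_*^8+H_*^{14}/R\big)\leq K^{30}\big(TK^{-7}+1+H_*^5/T\big).
\end{align*}
Both bounds are acceptable.

Next consider $\cW^\sharp$, where we may assume that $K\gg T^{1/3}$. Take $M=H_0^2\asymp T^{2/3}$, which again is $O(R^{1/2})$. By Lemma \ref{l:sector} we can take $B\asymp K^{3/2}T^{-1/2}\log T$. To find $\rho$, note that
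$$\nabla_P\sqrt{P(w)}=\frac{(a^2,ab,b^2)}{2\sqrt{P(w)}}=:(V_1,V_2,V_3).$$
The vector $w$ is recovered from $V$ by $s=V_2/V_3$ and $b=2V_3f_P(s)$, and this recovery is uniformly Lipschitz on our sector. Hence for distinct $w,w'\in\cW$, the $P$-gradient of $\sqrt{P(w)}-\sqrt{P(w')}$ has size $\gg|w-w'|\geq1$, while each of its $P$-derivatives is $O(|w-w'|)$. Integrating by parts in $P$, we see that distinct terms of $F$ have inner product $O_L(T^{-L})$ for every $L$. By Lemma \ref{l:sector} it follows that $\|F_J\|_2^2\ll K^2T^{-2/3}$, so we can take $\rho\asymp T^{1/3}/K$. Since $K\leq T$, we have
$$B^2M\lesssim K^3T^{-1/3},\qquad1+\frac{M^3}R\asymp\frac TK,\qquad1+\frac{M^4}R\asymp\frac{T^{5/3}}K.$$
Proposition \ref{p:inductive} now gives
\begin{align*}
TK^2\|F\|_{12}^{12}&\lesssim TK^2\cdot\frac{T^{1/3}}K\cdot\frac{K^{18}}{T^2}\cdot\frac TK=K^{18}T^{1/3},\\
TK^3\|F\|_{20}^{20}&\lesssim TK^3\cdot\frac{T^{1/3}}K\cdot\frac{K^{30}}{T^{10/3}}\cdot\frac{T^{8/3}}{K^2}=K^{30}T^{2/3}.
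\end{align*}
In this range $T^{2/3}\asymp H_*^5/T$, so \eqref{e:12} and \eqref{e:20} are proved.

For \eqref{e:90} we fix $b$ and consider
$$S_b(t,Q,\gamma)=\sum_{a:\,(a,b)\in\cW}A(Q,(a,b))\,e\Big(t\sqrt{Q(a,b)}+\sum_{j=0}^6\gamma_ja^j\Big).$$
For every $\alpha$ we have $|S(t,Q,\alpha)|\leq\sum_b\sup_\gamma|S_b(t,Q,\gamma)|$. Put $t=T\tau$ and $P=\tau^2Q$ as before, and now let $R=Tb$ and $\gamma_j=Tb^{1-j}\beta_j$. The phase becomes $R\,\phi(x,a/b)$, where $\phi$ is the phase in Lemma \ref{l:wronskian}(c). Let $F=\chi S_b$.

The slopes $a/b$ are $1/b$-separated, and $1/b\gg R^{-1/9}$ because $K\leq T^{1/8}$. So Proposition \ref{p:dec}, with $n=9$, decouples $F$ into its $O(K)$ individual terms. This gives $\|F\|_{90}\lesssim K^{1/2}$.

Each $\gamma_j$ runs over many periods as $\beta_j$ runs over $[-c,c]$. Apply Lemma \ref{l:sup} with $N_j=K^j$ for $0\leq j\leq6$, so that $\prod_jN_j=K^{21}$. As in \eqref{e:transfer} we obtain
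$$\int_{\cU}\sup_{t,\gamma}|S_b|^{90}\,dQ\ll1+TK^{22}\|F\|_{90}^{90}\lesssim TK^{22}\cdot K^{45}.$$
Taking ninetieth roots and summing over the $O(K)$ values of $b$ proves \eqref{e:90}.
\end{proof}

\begin{proof}[Proof of Theorems \ref{t:main} and \ref{t:centers}]
Fix $Q_0\in\cP_1$. Let $w_0\in\R^2$ be nonzero. Rational directions are dense and $Z$ is discrete. So there is a primitive integer vector, not parallel to $w_0$, whose $Q_0$-angle with $w_0$ has cotangent outside $Z$. Complete this vector to a basis of $\Z^2$ in which $w_0$ is a positive multiple of some $(s_0,1)$. The change of basis preserves $dQ$, the conditions on the amplitude, and the point $\alpha=0$. In the new basis, Proposition \ref{p:max} applies to an open sector containing $w_0$.

By compactness of the circle, we can partition $\R^2\setminus\{0\}$ into finitely many sectors. Each has the form $\{b>0,\ a/b\in I\}$ in its own basis, and Proposition \ref{p:max} holds on all of them with a common $\cU$ and $c$.

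In each sector, the terms of $\Sigma_T$ with $b\geq T/2$ contribute $O(1)$, by the rapid decay of $\hat\psi$. Divide $1\leq b<T/2$ into $O(T^{2\eta}\log T)$ intervals $[K,K')$ with $K'\leq(1+(3T)^{-2\eta})K$. Cover $[T/2,3T]$ by $O(1)$ intervals $[T',(1+c)T']$ with $T/2\leq T'\leq3T$. On each of them, $\Sigma_T$ is then $O(1)$ plus a sum of $O(T^{2\eta}\log T)$ terms $K^{-3/2}S$, where $S$ is as in \eqref{e:S} with $T'\asymp T$ in place of $T$.

We bound $K^{-3/2}S$ according to the size of $K$.
\begin{itemize}
\item For $K\leq T^{1/15}$, \eqref{e:90} gives $K^{-3/2}\|S^{**}\|_{90}\lesssim T^{37/1350}$.
\item For $T^{1/15}\leq K\leq T^{1/6}$, \eqref{e:20} gives $K^{-3/2}\|S^{**}\|_{20}\lesssim T^{2/75}$.
\item For $K\geq T^{1/6}$, \eqref{e:12} gives $K^{-3/2}\|S^*\|_{12}\lesssim T^{1/36}$, and \eqref{e:20} gives $K^{-3/2}\|S^{**}\|_{20}\lesssim T^{1/30}$.
\end{itemize}
Both $\frac{37}{1350}$ and $\frac2{75}$ are less than $\frac1{36}$. Since $S^*\leq S^{**}$, H\"older's inequality and the triangle inequality give
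$$\Big\|\sup_t|\Sigma_T(t,\cdot,0)|\Big\|_{L^{12}(\cU)}\lesssim T^{1/36},\qquad\Big\|\sup_{t,\alpha}|\Sigma_T(t,\cdot,\alpha)|\Big\|_{L^{20}(\cU)}\lesssim T^{1/30},$$
where $t$ ranges over $[T/2,3T]$.

A compact set $\cC\subset X_2$ is the image of a compact set of matrices $g$, and the corresponding forms $Q_g$ are covered by finitely many of the neighborhoods $\cU$. Apply Lemma \ref{l:smooth}, sum over dyadic ranges of the radius, and take $\eta$ small in terms of $\epsilon$. Bounded radii contribute $O_{\cC}(1)$. This proves \eqref{e:max12} and \eqref{e:max20}.

By \eqref{e:max12} and Markov's inequality, the set of $\Lambda\in\cC$ with
$$\sup_{1\leq t\leq2^k}|\cR_{B_t}(\Lambda)|\geq2^{k(19/36+2\epsilon)}$$
has measure $O(2^{-12k\epsilon})$. These measures are summable over $k$. Apply the Borel--Cantelli lemma along a sequence of compact sets exhausting $X_2$ and a sequence $\epsilon\to0$. This gives the almost sure statement of Theorem \ref{t:main}. That of Theorem \ref{t:centers} follows from \eqref{e:max20} in the same way.
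\end{proof}

\begin{rem}\label{r:loss}
For $T^{1/7}\leq K\leq T^{1/5}$, the estimate \eqref{e:20} has the conjectured strength, even uniformly in the center. The full loss $T^{1/36}$ in Theorem \ref{t:main} is incurred for $K\geq T^{1/3}$, and the losses near $K=T^{1/15}$ are only slightly smaller. A substantial improvement would have to address both ranges.
\end{rem}

\begin{proof}[Proof of Corollary \ref{c:weyl}]
The eigenvalues are $4\pi^2\|v\|^2$, with $v$ in the dual lattice of $\Lambda$. Passing to the dual lattice preserves $\mu$, so we can apply Theorem \ref{t:main} with $T=\sqrt E/(2\pi)$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{c:dim}]
Fix a compact $\cC\subset X_2$. For $T=2^k$, let $E_T$ be the set of $\Lambda\in\cC$ with $|\cR_{B_t}(\Lambda)|\geq T^\vartheta$ for some $t\in[T,2T]$. Every exceptional lattice in $\cC$ lies in infinitely many of the sets $E_T$.

Let $\Lambda\in E_T$, and let $h\in\SL_2(\R)$ be within $r_T=c_0T^{\vartheta-2}$ of the identity, where $c_0$ is a small constant. The ellipse $B_th$ lies between two discs of radii $t(1+O(r_T))$, whose areas differ by $O(c_0T^\vartheta)$. Hence $|\cR_{B_{t'}}(\Lambda h)|\geq T^\vartheta/2$ for some $t'\in[1,3T]$. By \eqref{e:max12}, applied on a compact neighborhood of $\cC$, the $r_T$-neighborhood of $E_T$ has measure $O(T^{19/3-12\vartheta+\epsilon})$. So $E_T$ is covered by $O(r_T^{-3}T^{19/3-12\vartheta+\epsilon})$ balls of radius $r_T$.

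If $\sigma>3-\frac{12\vartheta-19/3}{2-\vartheta}$ and $\epsilon$ is small, the sum of the $\sigma$-th powers of all these radii, over all $k$, converges. The exceptional set in $\cC$ therefore has zero $\sigma$-dimensional Hausdorff measure.
\end{proof}

\end{document}
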